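\documentclass[pre,onecolumn,nofootinbib]{revtex4}
\usepackage{amsmath}
\usepackage{amssymb}
\newcommand{\tO}{\tilde O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}

\begin{document}

\title{The joint statistics of the successive positions of a noisy pulled front, beyond the leading order}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We compute all the joint cumulants of the displacements of a front described by the Fisher-Kolmogorov-Petrovsky-Piscounov equation with a weak noise of variance $1/N$. A single formula covers the relaxation time $\log^2N$ and the diffusion time $\log^3N$, with an error $(\log N)^{-4/3+o(1)}$. It gives the time correlations of the velocity and the complete first correction to the statistics predicted by Brunet, Derrida, Mueller and Munier. We also obtain the long time growth rate of the exponential moments of the position, up to and including the order $1/\log^4N$. The results have no adjustable parameter. They follow from four properties of the front, which we prove.
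\end{abstract}

\maketitle

\section{Introduction}

The invasion of an unstable state, in a medium with a large number $N$ of particles per unit length, is modelled by the noisy Fisher-Kolmogorov-Petrovsky-Piscounov (FKPP) equation \cite{FKPP,MS95}
\begin{equation}
\partial_t h=\partial_x^2h+h-F(h)+\sqrt{h(1-h)/N}\;\eta(x,t),
\label{noisy}
\end{equation}
where $\eta$ is a normalized white noise. The usual choice is $F(h)=h^2$. We allow any convex $F\in C^2[0,1]$ with $F(0)=F'(0)=0$ and $F(1)=1$. Without noise the front is pulled and has velocity $2$. After a suitable translation its shape is $[Ax+o(1)]e^{-x}$ for large $x$ \cite{VS}. This defines a constant $A>0$, whose value for $F=h^2$ we call $\bar A$. We define the position $X_t$ of the noisy front by $\int_{X_t}^\infty h(x,t)\,dx=1$, and we write $L=\log N$.

Brunet and Derrida \cite{BD97} found that the noise lowers the velocity by $\pi^2/L^2$. Brunet, Derrida, Mueller and Munier \cite{BDMM} then described the motion as a succession of rare and independent jumps. From four hypotheses they predicted that $L$ should be replaced by $L+3\log L$ in the velocity, and that
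\begin{equation}
\frac{[\text{$n$-th cumulant of }X_t]}{t}\simeq\frac{2\pi^2\,n!\,\zeta(n)}{L^3},\qquad n\ge2.
\label{BDMM}
\end{equation}

Part of this picture has since been proved. The shift $\pi^2/L^2$ was established for (\ref{noisy}), with an error $O(\log L/L^3)$, by Mueller, Mytnik and Quastel \cite{MMQ}, and for particle models by B\'erard and Gou\'er\'e \cite{BG}. Berestycki, Berestycki and Schweinsberg \cite{BBS} analyzed branching Brownian motion with an absorbing wall. Building on their work, Maillard \cite{Maillard} proved that the position of a branching Brownian motion with $N$ selected particles converges, on the time scale $L^3$, to the L\'evy process with cumulants of the form (\ref{BDMM}). (Pushed fronts behave differently and have a Brownian limit \cite{EFHP}.)

A jump takes a time of order $L^2$ to be transmitted from the tip to the bulk, and jumps are separated by times of order $L^3$. The L\'evy description therefore misses two effects of relative order $1/L$: the jumps are not instantaneous, and they interact. In the present paper we determine both, for all the joint cumulants of the trajectory.

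Let $\ell=L+3\log L+O(1)$ be the large solution of
\begin{equation}
\ell-3\log\ell-\frac{\pi^2}{2\ell}=\log\frac{NA\bar A}{\pi^2}.
\label{ell}
\end{equation}
We need the function
\begin{equation}
\theta(\tau)=\sum_{j\ge1}(-1)^{j+1}j^2e^{-(j^2-1)\tau}\quad(\tau>0),\qquad\theta(\tau)=0\quad(\tau\le0).
\end{equation}
By partial fractions, it is the distribution function of a sum of independent exponential variables of rates $j^2-1$, $j\ge2$. So it increases from $0$ to $1$, and $\int_0^\infty(1-\theta)\,d\tau=3/4$. By Poisson summation it is $O(e^{-c/\tau})$ for small $\tau$. With $\Psi=\Gamma'/\Gamma$, we set
\begin{gather}
\cK(r)=\int_0^\infty\Big[(1+r\theta)\log\frac{1+r\theta}{1+r}+r(1-\theta)\Big]d\tau,\qquad
K(\lambda)=\int_0^\infty(1+r)^{\lambda-1}\cK(r)\,\frac{dr}{r^2},\label{K}\\
\Lambda_4(\lambda)=-\pi^2\lambda\Big\{3\big[1+\Psi(1-\lambda)\big]^2+4K(\lambda)\Big\},\\
\Lambda(\lambda)=2\lambda\sqrt{1-\frac{\pi^2}{\ell^2}}-\frac{2\pi^2}{\ell^3}\,\lambda\Psi(1-\lambda)+\frac{\Lambda_4(\lambda)}{\ell^4}.
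\end{gather}
The symbol $\tO(u)$ stands for a quantity bounded by $u$ times a fixed power of $\log L$. We write $\Delta_I$ for the increment of a function over a time interval $I$. Finally, $h_*$ is the shape equal to $1$ for $x\le1$, to $(\ell/\pi)\sin(\pi x/\ell)e^{-x}$ for $1<x<\ell$, and to $0$ beyond.

\medskip\noindent\textbf{Theorem 1.} \emph{Start from $h_*$ and fix $n\ge2$. Let $\mathcal R_{r,t_0}(t)=\log[1+r\theta(\pi^2(t-t_0)/\ell^2)]$. Uniformly over all intervals $I_1,\dots,I_n\subset[L^2\log^2L,\,L^3]$, the joint cumulant of the displacements is}
\begin{subequations}\label{results}
\begin{equation}
\boxed{\;\big\langle\Delta_{I_1}X\cdots\Delta_{I_n}X\big\rangle_c
=\frac{2\pi^2}{\ell^3}\int_{-\infty}^{\infty}\!dt_0\int_0^\infty\!\frac{dr}{r^2}\prod_{i=1}^n\Delta_{I_i}\mathcal R_{r,t_0}
+\frac{\Lambda_4^{(n)}(0)}{\ell^4}\,\big|I_1\cap\dots\cap I_n\big|+\tO(L^{-4/3}).\;}
\label{main}
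\end{equation}
\emph{The mean is $\langle\Delta_{I_1}X\rangle=\Lambda'(0)|I_1|+\tO(L^{-4/3})$.}

\medskip\noindent\textbf{Theorem 2.} \emph{Fix $0<\lambda<1$. For any initial condition with values in $[0,1]$, equal to $1$ far on the left and to $0$ far on the right, the lower and upper limits as $t\to\infty$ satisfy}
\begin{equation}
\boxed{\;\liminf_{t\to\infty}\frac{\log\langle e^{\lambda X_t}\rangle}{t},\ \ \limsup_{t\to\infty}\frac{\log\langle e^{\lambda X_t}\rangle}{t}\;=\;\Lambda(\lambda)+\tO(L^{-13/3}).\;}
\label{long}
\end{equation}
\end{subequations}

For intervals of length of order $L^2$, the first term of (\ref{main}) is of order $1/L$ and gives the leading behavior. For identical intervals of length of order $L^3$, it reduces to (\ref{BDMM}) up to corrections which vanish with $1/L$. The second term is then of order $1/L$. In both cases the error is smaller. The nonlinearity $F$ enters only through the number $A$ in (\ref{ell}).

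The first term of (\ref{main}) describes independent jumps with a delayed response. Such a time dependent shift was considered at the phenomenological level by Mueller and Munier \cite{MM10}, and a theta function also governs the moving barrier of \cite{Maillard}. The second term is absent from any theory of independent jumps.

Our main tool is an exponential functional whose test function solves the FKPP equation backwards in time. This is a classical device \cite{Tribe,HT}, and Hallatschek \cite{Hallatschek} interpreted such test functions as fixation probabilities. We use without proof that (\ref{noisy}) has a solution, unique in law, which keeps a bounded interface (Theorem~1.1 of \cite{MMR}). It follows that the solution is a strong Markov process, and that ordered initial conditions can be coupled so as to stay ordered (Section~1 of \cite{MMQ}).

In section~\ref{sec:picture} we state four properties of the front and deduce (\ref{results}) from them. They are proved in section~\ref{sec:proofs}. Section~\ref{sec:meas} gives some measurable consequences.

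\section{The picture and its consequences}\label{sec:picture}

The front has two ends. In the bulk, the equation is nonlinear but the noise is negligible. At the tip it is noisy but linear, and the backward equation removes this noise exactly. We follow two amplitudes: $Z$, which predicts where the front will be, and $J$, which says where the bulk is now. They coincide at the leading order, and our task is to find their joint law at the next one.

\subsection{Notations}

The letters $c,C$ denote positive constants. We set
\begin{gather*}
q=\log L,\qquad k=\frac\pi\ell,\qquad\gamma=\sqrt{1-k^2},\qquad\mu=\frac{2\pi^2}{\ell^3},\qquad\epsilon=\frac{\mu}{k^2}=\frac2\ell,\\
R=q^6,\qquad y=\ell^{2/3},\qquad T=\frac{q^2}{k^2},\qquad S(x)=\frac{\sin kx}{k},\qquad g(z)=z\log z.
\end{gather*}
Let $S_0$, $S_-$, $S_+$ be the sine arches with unit slope at the ends of $[0,\ell]$, $[R,\ell-R]$, $[-R,\ell+R]$, extended by zero. One has $\mu\int S_0^2=1$ and $S_\pm=S_0+\tO(1)$. From now on we work in the frame of velocity $2\gamma$, and we write $\tilde\Lambda=\Lambda-2\gamma\lambda$.

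In this frame the noiseless equation has a decreasing stationary solution $U$ on $(-\infty,\ell]$, with $U(-\infty)=1$ and $U(\ell)=0$. By appendix~\ref{waves}, after changing $A$ by $O(k^2)$,
\begin{equation}
\Phi(x)\equiv e^{\gamma x}U(x)/A=S(x)+O(e^{-x/2})\qquad(0\le x\le\ell),
\label{Phi}
\end{equation}
and the same holds for the derivatives. Bars refer to the case $F=h^2$. We also change $\ell$ by $O(\ell^{-2})$ so that, exactly, $\mu=2NA\bar Ae^{-\gamma\ell}$. This does not affect (\ref{results}).

The field $\phi=e^{\gamma x}h/A$ obeys
\begin{equation}
\partial_t\phi=\phi''+k^2\phi-\cN+\text{noise},\qquad\cN=e^{\gamma x}F(h)/A.
\label{phi}
\end{equation}
The noiseless equation has the stationary solutions $\phi_J(x)=J\,\Phi(x-\gamma^{-1}\log J)$. For $\alpha=e^{-\gamma a}$, let $\psi_\alpha(x)=\alpha\bar\Phi(a+\ell-x)\mathbf 1_{x>a}$. Let $\chi$ be the multiple of $\mathbf 1_{[y,2y]}$ such that $\mu\int\chi S=1$. Our observables are
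\begin{equation}
Z_\alpha=\mu\!\int\!\phi\,\psi_\alpha=2N\!\int_a^\infty\! h(x)\,\bar U(a+\ell-x)\,dx,\qquad
J=\mu\!\int\!\phi\,\chi,\qquad Z_-=\mu\!\int\!\phi\,S_-,\qquad Y=\ell^{-2}\!\int\!\phi.
\end{equation}
One always has $Z_\alpha\le C\alpha Y$ and $Z_-\le CY$. Moreover $e^{-k^2t}Y_t$ is a supermartingale.

We call $\xi$ a \emph{reference point} of a configuration if $\mu\int\phi(x)S_-(x-\xi)dx=e^{\gamma\xi}$. We then set $\rho=Ye^{-\gamma\xi}\ge c$, and we say that the configuration is \emph{regular} if $\rho\le e^{q^3}$. The shape $h_*$ has a reference point $\xi=O(1)$, with $\rho\le C$.

A \emph{block} is the evolution during $0\le t\le C_0T$ of a regular configuration, translated so that $\xi=0$. Here $C_0$ is any fixed number. In appendix~\ref{noise} we define a decreasing family of events $\cA_t$, of probability $1-O(e^{-cq^5})$, on which $Y\le e^{q^5}$ up to time $t$. A prime, as in $\langle\cdot\rangle'$, denotes the average conditioned on $\cA_t$, where $t$ is the latest time involved.

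\subsection{Four properties of the front}

The following statements hold uniformly in any block.

\begin{enumerate}
\item \emph{The shape is close to the sine arch.} For $t\ge T/4$ one has $\phi\ge S_0-\tO(1)$ on $\cA_t$, and
\begin{equation}
\Big\langle\int|\phi-S_0|\Big\rangle'=\tO(\rho L),\qquad\langle\phi(x)\rangle'\le S_0(x)+\tO(\rho)\quad(-R\le x\le\ell+R).
\label{P1}
\end{equation}
For $|\log\alpha|\le2q^4$, both $\psi_\alpha/\alpha$ and $\partial_\alpha\psi_\alpha$ are $S_0+\tO(1)$, and $\psi_\alpha\ge\alpha S_-/2$. Hence
\begin{equation}
\big\langle|Z_\alpha/\alpha-1|+|\partial_\alpha Z_\alpha-1|\big\rangle'=\tO(\rho/L),\qquad Z_\alpha\ge\alpha Z_-/2\ge\alpha/4\ \text{ on }\cA_t.
\label{Z}
\end{equation}

\item \emph{The bulk follows $J$.} For $t\ge T/2$ there is a random $m_t\ge0$, with $\langle m_t\rangle'=\tO(\rho/L)$, such that on $\cA_t$
\begin{equation}
J=1+\tO(m),\qquad\phi=\phi_J+\tO(m/y)\ \text{ on }[-R,R],\qquad X_t=x_0+\gamma^{-1}\log J+\tO(m/y),
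\label{P2}
\end{equation}
where $x_0=O(1)$ is a constant. Moreover $J\ge1/2$ and $X_t\ge-C$ on $\cA_t$, and $\langle(J-q^CZ_-)_+\rangle'=\tO(\rho L^{-3})$.

\item \emph{Only the bulk makes the law of $Z_\alpha$ evolve.} For $T\le t_1\le t_2$ and $e^{-q^4}\le\alpha\le L$,
\begin{equation}
\Big[\big\langle e^{-Z_\alpha}\big\rangle\Big]_{t_1}^{t_2}=\mu\int_{t_1}^{t_2}dt\,\Big\{\big\langle e^{-Z_\alpha}g(\alpha J)\big\rangle'+\tO\big(\alpha e^{-\alpha/4}\rho L^{-5/3}\big)\Big\}+O(e^{-cq^5}).
\label{P3}
\end{equation}

\item \emph{The joint law is known to the order $1/L$.} Take a fixed number of times $t_j\in[T,t]$ and of reals $s_j\ge0$. Let $\alpha\ge e^{-q^4}$ and $\beta=\alpha+\sum s_j\le q^8$. Then
\begin{equation}
\big\langle e^{-Z_\alpha(t)-\sum_js_jJ_{t_j}}\big\rangle'=\big\langle e^{-Z_\beta(t)}\big\rangle'+\epsilon\,e^{-\beta}\,\Xi+\tO(\beta\rho L^{-5/3}),
\label{P4}
\end{equation}
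where
\begin{equation}
\Xi=k^2\int_{-\infty}^t\big[g(\bar J_0(t'))-g(\beta)\big]dt',\qquad\bar J_0(t')=\alpha+\sum_js_j\,\theta\big(k^2(t_j-t')\big).
\label{Xi}
\end{equation}
\end{enumerate}

\subsection{How (\ref{results}) follows from these properties}

\subsubsection{One block}

Given $h$, the function $a\mapsto e^{-Z_\alpha}$ is the distribution function of a random point. Let $\hat X$ be the maximum of this point and of $-q/\gamma$. Take a complex $\lambda$, put $\nu=\lambda/\gamma$, and assume $|\nu|\le\nu_0$ for a fixed $\nu_0<1$. Then
\begin{equation}
G_t\equiv\langle e^{\lambda\hat X_t}\rangle=1+\nu\int_0^L\frac{d\alpha}{\alpha^{1+\nu}}\Big(\mathbf 1_{\alpha<1}-\langle e^{-Z_\alpha}\rangle\Big)=\Gamma(1-\nu)+\tO(\rho/L)\qquad(t\ge T),
\label{G}
\end{equation}
by (\ref{Z}). We use freely three simplifications, all of which cost less than any power of $1/L$. The region $\alpha<e^{-q^4}$ can be dropped, because $Z_\alpha\le C\alpha Y$. Values $\beta>q^8$ can be dropped, because $Z_\alpha\ge\alpha/4$ and $J\ge1/2$. The conditioning on $\cA_t$ can be added or removed in $G_t$, by H\"older's inequality and $\langle Y\rangle\le e^{Cq^3}$.

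In this paragraph we replace $J$ by $\min(J,q^CZ_-)$. By the second property, this does not change the errors in (\ref{P3}) and (\ref{P4}). Let $\cQ(\sigma)$ be the integral expression in (\ref{G}), with $\langle e^{-Z_\alpha-\sigma\alpha J}\rangle'$ in place of $\langle e^{-Z_\alpha}\rangle$. With $\gamma_E$ Euler's constant, one has $g(z)=-\int_0^\infty(\log\sigma+\gamma_E)z^2e^{-\sigma z}d\sigma$. So (\ref{P3}) reads, in integrated form,
\begin{equation}
\partial_tG_t=-\mu\,\mathcal D[\cQ]+\tO(\rho L^{-14/3}),\qquad\mathcal D[\cQ]=\int_0^\infty(\log\sigma+\gamma_E)\,\cQ''(\sigma)\,d\sigma.
\label{dG}
\end{equation}

We apply (\ref{P4}) with a single time $t_1=t$ and $s_1=\sigma\alpha$. Then $\beta=\alpha(1+\sigma)$, and (\ref{K}) gives $\Xi=\alpha[\cK(\sigma)-\frac34\sigma(1+\log\beta)]$. In the integral over $\alpha$, the first term of (\ref{P4}) gives $(1+\sigma)^\nu G_t$ by a change of variable. The second is proportional to $\epsilon\Gamma(1-\nu)$, in which (\ref{G}) allows us to replace $\Gamma(1-\nu)$ by $G_t$. Therefore $\cQ=G_t\cQ_0+E$, with
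\begin{equation}
\cQ_0(\sigma)=(1+\sigma)^\nu-\epsilon\nu(1+\sigma)^{\nu-1}\Big\{\cK(\sigma)-\tfrac34\sigma\big[1+\Psi(1-\nu)\big]\Big\}.
\end{equation}

The error $E$ obeys three bounds.
\begin{itemize}
\item For $\sigma\le e^{q^2}$, (\ref{P4}) gives $E=\tO(\rho L^{-5/3})(1+\sigma)^{\nu_0}$.
\item For larger $\sigma$, the first moments of $Z_\alpha$ and $J$ give $E=\tO(\rho)\,\sigma^{\nu_0}$.
\item For $\sigma\le1$ one has $E''=\tO(\rho/L)$. Indeed $\cQ''$ is an integral of $\langle z^2e^{-Z_\alpha-\sigma z}\rangle'$ with $z=\alpha J$. This function of $(z,Z_\alpha)$ has a Lipschitz constant $\tO(1)$ on the cone $z\le2q^CZ_\alpha$, and $\langle|z-\alpha|+|Z_\alpha-\alpha|\rangle'=\tO(\alpha\rho/L)$.
\end{itemize}
With $\sigma_0=L^{-1/3}$, two integrations by parts give
\begin{equation*}
\mathcal D[E]=\int_0^{\sigma_0}(\log\sigma+\gamma_E)E''d\sigma-(\log\sigma_0+\gamma_E)E'(\sigma_0)+\frac{E(\sigma_0)}{\sigma_0}-\int_{\sigma_0}^\infty\frac{E}{\sigma^2}\,d\sigma.
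\end{equation*}
By Taylor's formula, $|E'(\sigma_0)|\le2\sup_{[0,1]}|E|/\sigma_0+\sigma_0\sup_{[0,1]}|E''|$. Hence $\mathcal D[E]=\tO(\rho L^{-4/3})$.

It remains to compute $\mathcal D[\cQ_0]$. A beta integral gives $\mathcal D[(1+\sigma)^\nu]=\nu\Psi(1-\nu)$. Subtracting the same formula at $\nu-1$ gives $\mathcal D[\sigma(1+\sigma)^{\nu-1}]=1+\Psi(1-\nu)$. As $\cK(\sigma)=O(\sigma^2)$ near zero, integration by parts gives $\mathcal D[(1+\sigma)^{\nu-1}\cK]=-K(\nu)$. Thus
\begin{equation*}
\mathcal D[\cQ_0]=\nu\Psi(1-\nu)+\epsilon\nu\Big\{K(\nu)+\tfrac34\big[1+\Psi(1-\nu)\big]^2\Big\}.
\end{equation*}
Since $\mu\epsilon=4\pi^2/\ell^4$ and $\nu=\lambda+O(k^2)$, we obtain from (\ref{dG})
\begin{equation}
G_t=e^{(t-T)\tilde\Lambda(\lambda)}\,G_T+\tO(\rho L^{-7/3}),\qquad T\le t\le C_0T.
\label{block}
\end{equation}

\subsubsection{Successive blocks and the long time limit}

We start from $h_*$ and observe the front at the times $nT$. Consider one block. On $\cA_T$, the first property gives $\mu\int\phi(x)S_-(x+1)dx>e^{-\gamma}$ at time $T$. By continuity, the new configuration has a smallest reference point $\xi_1\ge-1$. We call the step \emph{exceptional} if $\cA_T$ fails or if $\rho_1>e^{q^3}$. For real $\lambda$, (\ref{P1}) gives
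\begin{equation}
\langle\rho_1e^{\lambda\xi_1}\rangle'\le C\langle Y_T\rangle'\le C+\tO(\rho/L),\qquad
\big\langle(1+Y_T^{\nu_0})\,\mathbf 1_{\rm exceptional}\big\rangle\le e^{-cq^3}\rho.
\label{exc}
\end{equation}
The second bound uses H\"older's inequality off $\cA_T$, and $Y_T\ge e^{q^3-1}$ otherwise.

We deal with exceptional steps in two ways. In the \emph{lower} chain the realization is discarded. In the \emph{upper} chain, $h$ is replaced by $\max[h,h_*(\cdot-\xi')]$ with $e^{\gamma\xi'}=Y_T$. The resulting configuration has a reference point $\xi'+O(1)$ and $\rho\le C$. For either chain let
\begin{equation*}
e_n=\langle e^{\lambda\xi_n}\rangle,\qquad H_n=\langle\rho_ne^{\lambda\xi_n}\rangle,\qquad M_n=\langle e^{\lambda\xi_n}G_T^{(n)}\rangle,
\end{equation*}
where $G^{(n)}$ refers to the block which starts at time $nT$. Equations (\ref{exc}), (\ref{G}) and (\ref{block}) give respectively
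\begin{equation}
H_{n+1}\le Ce_n+\tO(L^{-1})H_n,\qquad M_n=\Gamma(1-\nu)e_n+\tO(L^{-1})H_n,\qquad M_{n+1}=e^{T\tilde\Lambda}M_n+\tO(L^{-7/3})H_n.
\label{rec}
\end{equation}
In the last relation, the Markov property identifies $G^{(n)}_{2T}$ with $G_T^{(n+1)}$, up to two corrections. Exceptional steps contribute at most $e^{Cq^2-cq^3}H_n$, by (\ref{exc}). The lower bound imposed on $\hat X$ moves from $-q/\gamma$ to $\xi_1-q/\gamma$, but by (\ref{Z}) the probability that $\hat X$ comes that low is $O(e^{-cq^5})$.

Since $H_0\le CM_0$, an induction on (\ref{rec}) shows that $H_n\le CM_n$ for all $n$, with a constant independent of $n$ and $N$. Consequently $e_n$, $H_n$ and $M_n$ are comparable, and
\begin{equation}
M_{n+1}/M_n=\exp\big\{T\big[\tilde\Lambda(\lambda)+\tO(L^{-13/3})\big]\big\}.
\label{growth}
\end{equation}

Now let $0<\lambda<1$ and $t\in[(n+1)T,(n+2)T]$. The lower chain gives $\langle e^{\lambda X_t}\rangle\ge c\,e_n$, because $X_t\ge\xi_n-C$ on the event $\cA$ of block $n$. The upper chain dominates the true front, and $e^{\gamma X_t}\le A\ell^2Y_t$. So it gives $\langle e^{\lambda X_t}\rangle\le C_NH_n$, with $C_N$ independent of $n$. Any initial condition of Theorem~2 lies between two translates of $h_*$. This proves (\ref{long}).

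\subsubsection{Several times}

We now restrict ourselves to times $t\le2L^3$ and use the lower chain. Equation (\ref{growth}) with $\lambda=0$ and $\lambda=\pm1/2$ gives $\langle\rho_n\rangle\le C$ and $\langle e^{\pm\xi_n/2}\rangle\le C$. So, outside an event of probability $O(e^{-cq^3})$, no step is exceptional and $|\xi_n|\le q^5$. At the finitely many times considered we then have $|X_t|\le q^6$.

All moments of $X_t$ are bounded by powers of $L$. For the upper tail use $Y_t$. For the lower tail use that $\langle1-h\rangle$ is a subsolution of the heat equation, with the drift of the moving frame. We may therefore truncate $X_t$ to $[-q^6,q^6]$ without changing its cumulants at our accuracy. For complex $\lambda_j=O(q^{-6})$, all the weights $e^{\lambda_jX_{t_j}}$ are then bounded, and exceptional events can be ignored.

For $\nu=O(q^{-6})$ and $s_0=e^{-q^6}$, introduce the complex measure
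\begin{equation*}
\omega_\nu(ds)=\frac{1}{\Gamma(1-\nu)}\Big[s_0^{-\nu}\delta_0(ds)-\nu s^{-\nu-1}\mathbf 1_{s_0<s<q^7}\,ds\Big].
\end{equation*}
Its total variation is bounded, and $\int e^{-sz}\omega_\nu(ds)=z^\nu+O(e^{-cR})$ for $1/2\le z\le e^{R/2}$. We use (\ref{P4}) with $\alpha=e^{-q^4}$, which amounts to $\alpha=0$. Take first a single time $t_1=t$, integrate against $\omega_\nu$, and use (\ref{P2}) and (\ref{G}). One gets
\begin{equation}
\langle e^{\lambda X_t}\rangle'=c_N(\lambda)\,G_t+\tO(\rho L^{-5/3}),
\label{conv}
\end{equation}
where $c_N(\lambda)=1+o(1)$ depends neither on $t$ nor on the configuration.

For times $t_j$ and tilts $\lambda_j$ with $\sum\lambda_j=0$, write $\theta_j=\theta(k^2(t_j-t'))$ and define
\begin{gather}
\mathcal J(t')=\int_0^\infty\frac{dr}{r^2}\Big[\prod_j(1+r\theta_j)^{\lambda_j}-1-r\mathbf 1_{r<1}\sum_j\lambda_j\theta_j\Big]-(1-\gamma_E)\sum_j\lambda_j\theta_j,\label{calJ}\\
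\mathcal W=\int_{-\infty}^\infty dt'\Big[\mu\,\mathcal J(t')+\ell^{-4}\Lambda_4\Big(\sum_{t_j>t'}\lambda_j\Big)\Big].
\end{gather}
Because $g(z)=\int_0^\infty(e^{-rz}-1+rz\mathbf 1_{r<1})r^{-2}dr+(1-\gamma_E)z$, the expression (\ref{calJ}) is, up to $O(e^{-cR})$, the integral of $e^{-\sum s_j}g(\sum s_j\theta_j)$ against $\prod\omega_{\lambda_j}(ds_j)$. This holds for any family of tilts. For a single tilt $\lambda$ with $\theta=1$, its value is $-\lambda\Psi(1-\lambda)$.

We claim that each of the two following operations changes $e^{-\mathcal W}\langle e^{\sum\lambda_jX_{t_j}}\rangle$ by at most $\tO(L^{-4/3})$.

(a) \emph{If the last time exceeds the previous one by more than $2T$, reduce this gap to $2T$.} Condition on the configuration at the first multiple of $T$ after the previous time. Iterate (\ref{block}) over at most $L$ blocks, and use (\ref{conv}) at both ends. Since $\langle\rho_n\rangle\le C$, the total error is $\tO(L^{-4/3})$. The average is thus divided by $e^{\tilde\Lambda(\lambda)u}$, where $u$ is the time removed and $\lambda$ the last tilt. In $\mathcal W$ one has removed a stretch of length $u$ on which the integrand is $\tilde\Lambda(\lambda)$, up to $O(e^{-cq^2})$.

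(b) \emph{If the last times form a group of length $O(T)$, separated by at least $2T$ from the earlier ones, move them all to the last time $t$ of the group.} Condition on a multiple of $T$ which precedes the group by a time between $T$ and $2T$. Subtract the versions of (\ref{P4}) before and after the move. The terms $\langle e^{-Z_\beta}\rangle'$ cancel. Integrate the rest against $\prod\omega_{\nu_j}$, with $\nu_j=\lambda_j/\gamma$. With $\nu=\sum\nu_j$ over the group, this gives
\begin{equation*}
\Big\langle\prod_jJ_{t_j}^{\nu_j}\Big\rangle'=\langle J_t^{\nu}\rangle'+\mu\int dt'\big[\mathcal J_{\rm before}-\mathcal J_{\rm after}\big]+\tO(\rho L^{-5/3}),
\end{equation*}
where the $\mathcal J$ are those of the group alone. The integral term is $\tO(1/L)$, while $\langle J_t^\nu\rangle'=1+\tO(\rho/L)$. So the correction can be exponentiated, and (\ref{P2}) converts $J$ into $X$. The same integral is the change in $\mathcal W$, up to $\tO(L^{-2})$. This proves the claim.

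A bounded number of these operations merges all the times into one. The total tilt is then zero, the average is $1$ and $\mathcal W=0$. As $\mathcal W$ is bounded,
\begin{equation}
\log\big\langle e^{\sum_j\lambda_jX_{t_j}}\big\rangle=\mathcal W+\tO(L^{-4/3}).
\end{equation}
Both sides are analytic on a polydisc of radius of order $q^{-6}$. By Cauchy's formula, their derivatives at the origin also agree up to $\tO(L^{-4/3})$. Take $\sum_j\lambda_jX_{t_j}=\sum_i\kappa_i\Delta_{I_i}X$. Then $\sum_{t_j>t'}\lambda_j=\sum_i\kappa_i\mathbf 1_{I_i}(t')$, and the product in (\ref{calJ}) is $\exp\sum_i\kappa_i\Delta_{I_i}\mathcal R_{r,t'}$. The coefficient of $\kappa_1\cdots\kappa_n$ is (\ref{main}). The linear term is $\tilde\Lambda'(0)|I_1|$. This proves Theorem~1.

\section{Proofs of the four properties}\label{sec:proofs}

Appendix~\ref{noise} provides three facts, valid on $\cA_t$.
\begin{itemize}
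\item[(i)] For $x\le\ell-R$, the field $\phi$ differs by $O(e^{-cR})$ from a function which solves (\ref{phi}) with the noise replaced by a source $O(e^{-cR})$. We may thus apply the maximum principle in this region, at the cost of errors $O(e^{-cR})$.
\item[(ii)] One has $\phi\le e^{2q^5}[1+t^{-1/2}+(1+x^2)e^{\gamma(x-\ell)/2}]$. In particular $h\le e^{-R/2}(1+t^{-1/2})$ for $x\ge R$.
\item[(iii)] For each $t\ge2$, the probability that $\cA_t$ holds and that $h(\cdot,t)$ does not vanish on $[\ell+R,\infty)$ is at most $e^{2q^5-\gamma R}$.
\end{itemize}
Note also that $\phi\le e^{\gamma x}/A$, so that $\phi=O(e^{-cR})$ for $x\le-R$.

\subsection{First property}

Let $P^\pm_t$ be the semigroups of $\partial_x^2+k^2$, with absorbing boundaries, on the supports of $S_\pm$. Their top eigenvalues are $\tO(L^{-3})$ and their gaps are larger than $k^2$. Since $|\sin jx|\le j\sin x$ on $[0,\pi]$, any $f\ge0$ satisfies
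\begin{equation}
P_t^\pm f=\big[1+\tO(1/L)\big]\,S_\pm\;\mu\!\int\! fS_\pm,\qquad T/5\le t\le C_0T.
\label{spec}
\end{equation}
By (ii) and $h\le1$, the time integral of $\sup_{[R,\ell-R]}\cN$ is $O(e^{-cR})$. So (i) gives, for $t'<t$,
\begin{equation}
\phi(\cdot,t)\ge P^-_{t-t'}\phi(\cdot,t')-O(e^{-cR}).
\label{lower}
\end{equation}
With $t'=0$, where $Z_-=1$, this is the announced lower bound.

For the upper bound, test (\ref{phi}) against the kernel of $P^+$ between the times $2$ and $t$. Stop when $\cA$ fails, and drop the term $-\cN$. The boundary term at $-R$ is $O(e^{-cR})$. So is the average of the one at $\ell+R$, because (ii) and (iii) give $\langle\phi(\ell+R)\rangle'\le e^{Cq^5+\gamma R/2-\gamma R}$. At time $2$, $\langle\phi\rangle$ is bounded by the free linear evolution of the initial condition. Hence $\mu\int\langle\phi(\cdot,2)\rangle S_+\le Z_-(0)+\tO(\mu\ell^2\rho)=1+\tO(\rho/L)$, and (\ref{spec}) gives the second part of (\ref{P1}).

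Together with the lower bound, this yields $\langle|\phi-S_0|\rangle'=\tO(\rho)$ on $[-R,\ell+R]$. The region $x>\ell+R$ contributes $O(e^{-cR})$ to the integral in (\ref{P1}), by (iii) and $Y\le e^{q^5}$.

\subsection{Second property}

We state the key step so that it also applies to the backward equation. Let $T_1=\ell^2/R$ and $\phi_0=0$.

\medskip\noindent\textbf{Lemma.} \emph{Let $0\le\phi\le\min(e^{Cq^5},e^{\gamma x}/A)$ solve the noiseless equation (\ref{phi}), in the sense of (i), for $-R\le x\le\ell/2$ and times in $[t-T_1,t]$. Assume that $J=\mu\int\phi(\cdot,t)\chi\ge e^{-q^5}$. For $J_0=0$ or $1$, put}
\begin{equation*}
m=e^{-cR}+\ell^{-2}\int_{-R}^{\ell/2}|\phi(x,t-T_1)-\phi_{J_0}(x)|\,dx.
\end{equation*}
\emph{Then $J=J_0+\tO(m)$, and $\phi(\cdot,t)=\phi_J+\tO(m/y)$ on $[-R,R]$.}

\medskip
The difference $D=\phi-\phi_{J_0}$ solves $\partial_tD=D''+k^2D-VD$, with $V\ge0$ because $F$ is nondecreasing. During a time $T_1$, the influence of a boundary at a distance of order $\ell$ is $O(e^{-cR})$. So, for $x\le\ell/4$, $|D|$ is bounded by the heat evolution of its initial value with absorption at $-R$. The kernel is at most $C(x+R)/T_1$ after a time $T_1/2$. Therefore
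\begin{equation}
|D|\le\tO(m)\,(x+R)\qquad\text{for }x\le\ell/4\text{ and times in }[t-T_1/2,t].
\label{D}
\end{equation}

For $x\ge R$ one has $V=O(e^{-cR})$. Let $D_1$ solve the linear equation on $[R,\infty)$, with absorption at $R$, starting from $D\mathbf 1_{[R,\ell/4]}$ at time $t-T_1/2$. By (\ref{D}) at $x=R$, we have $D=D_1+\tO(m)$ for $R\le x\le\ell/8$. The initial mass of $|D_1|$ is $\tO(m\ell^2)$. After time $t-T_1/4$, the heat kernel thus gives $\partial_xD_1=\tO(m)$, while $\partial_x^3D_1$ and $\partial_t\partial_xD_1$ are $\tO(m/\ell^2)$. Also $D_1$ is odd around $R$. As $y^3=\ell^2$, there is a number $j=\tO(m)$ such that
\begin{equation*}
D=jS(x)+\tO(m)\qquad\text{for }R\le x\le2y\text{ and times in }[t-Ry^2,t].
\end{equation*}
Testing against $\chi$, for which $\mu\int\chi=O(1/y)$, gives $J=J_0+j+\tO(m/y)$.

By (\ref{Phi}), $\phi_J(y)-\phi_{J_0}(y)=(J-J_0)S(y)+\tO(m)$. Hence $\phi-\phi_J=\tO(m)$ at $x=y$ during $[t-Ry^2,t]$. On $[-R,y]$, this difference again solves a linear equation with a nonnegative potential. Its initial value is damped by a factor $e^{-cR}$ during the time $Ry^2$. The maximum principle then gives $|\phi-\phi_J|\le\tO(m)(x+R)/y$ at time $t$. The lemma is proved.

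We apply it with $J_0=1$. The first property gives $J\ge1/2$ and $\langle m\rangle'=\tO(\rho/L)$. It also gives $\phi(y)\ge\phi_{1/2}(y)$ at all times after $T/4$. Comparison on $[-R,y]$ yields $\phi\ge\phi_{1/2}-O(e^{-cR})$, whence $X_t\ge-C$.

The mass of $h$ beyond $R$ is $O(e^{-cR})$. So the formula for $X_t$ in (\ref{P2}), with $\int_{x_0}^\ell U=1$, follows from that for $\phi$ when $m/y\le q^{-C}$. Otherwise it is trivial, as both sides are $\tO(1)$.

Finally, the kernel with absorption at $-R$ is also at most $C(x+R)(x'+R)T_1^{-3/2}$. Up to $O(e^{-cR})$, this gives
\begin{equation*}
J\le\tO(\mu)\int_{-R}^{\ell/2}(x+R)\,\phi(x,t-T_1)\,dx\le\tO(1)\,Z_-(t-T_1)+\tO(\mu)\int_{-R}^{2R}\phi(x,t-T_1)\,dx.
\end{equation*}
By (\ref{lower}), $Z_-(t-T_1)\le2Z_-(t)$. By (\ref{P1}), the last term has an average $\tO(\rho L^{-3})$.

\subsection{Third property}

Let $\psi$ vanish for $x\le a$ and solve, for $x>a$, the backward equation
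\begin{equation}
-\partial_t\psi=\psi''+k^2\psi-W\psi,\qquad W=\bar Ae^{\gamma(x-\ell)}\psi\in[0,1].
\label{back}
\end{equation}
Put $Z=\mu\int\phi\psi=2N\int hW$. The It\^o correction to $e^{-Z}$ is $2Ne^{-Z}\int h(1-h)W^2$. Its part linear in $h$ cancels the term $W\psi$ of (\ref{back}) exactly. Thus $e^{-Z}+\int e^{-Z}B\,dt$ is a martingale, with
\begin{equation}
B=\mu\Big[\phi(a)\psi'(a)-\int\cN\psi+\int hW\phi\psi\Big].
\label{B}
\end{equation}
We stop it when $\cA$ fails, which costs $O(e^{-cq^5})$. For $t\ge1$, (ii) shows that $h=O(e^{-cR})$ for $x\ge R$. For the test functions used below, $W=O(e^{-cR})$ for $x\le R$. So the last integral, and the part $x>R$ of the first, contribute $O(e^{-cR})Z$ to $B$ and can be dropped.

Take the stationary solution $\psi=\psi_\alpha$. On $[a,R]$ it equals $\alpha S(x-a)$, up to negligible terms. If $\phi=\phi_J$, then $\cN=\phi_J''+k^2\phi_J$. Two integrations by parts and (\ref{Phi}) give
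\begin{equation}
\phi_J(a)-\int_a^R\cN\,S(x-a)\,dx=J\,S\big(a-\gamma^{-1}\log J\big)+O(e^{-cR})=-J\log(\alpha J)+\tO(J/L^2).
\label{wr}
\end{equation}
Since $\cN$ is a Lipschitz function of $\phi$, (\ref{P2}) gives $B=-\mu g(\alpha J)+\mu\alpha\,\tO(m/y+J/L^2)$. With $Z_\alpha\ge\alpha/4$ and $\langle m\rangle'/y=\tO(\rho L^{-5/3})$, this is (\ref{P3}).

\subsection{Fourth property}

We solve (\ref{back}) on $x>0$, from the time $t$ back to $T/2$. At time $t$ we take $\psi=\alpha S$ on $[0,y]$ and $\psi=\psi_\alpha$ beyond. When crossing each time $t_j$ we add $s_j\chi$. By (\ref{P1}), the modification of $\psi_\alpha$ for $x\le y$ changes $Z_\alpha$ on average by $\tO(\alpha\rho\mu y^2)=\tO(\alpha\rho L^{-5/3})$. We first describe this deterministic solution, and then use the martingale.

\paragraph{The tip.} Since $W\le1$, $\psi$ is $O(e^{-cR})$ for $x\ge\ell+R$. So it is bounded by the solution of the linear equation on $[0,\ell+R]$. This gives $\psi=\tO(\beta\ell)$ for $x\ge\ell/2$, and $\psi=\tO(\beta)$ at $x=\ell-R$. On $[0,\ell-R]$ the term $W\psi$ is $O(e^{-cR})$, and comparison on $[R,\ell-R]$ gives $\psi\ge\alpha S_-/3-O(e^{-cR})$.

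A solution of the linear equation on $[0,\ell-R]$ is bounded, during a block, by $\tO(1)$ times its initial and boundary data. This follows by comparison with the explicit solution $-(x/\ell)\cos kx+(C+2k^2u/\pi)\sin kx$, where $u$ is the elapsed time.

Let $\psi^0$ solve the linear equation on $[0,\ell]$, with absorbing boundaries, starting from $\alpha S$ and receiving the same injections. By the bound just given, $\psi-\psi^0=\tO(\beta)$ on $[0,\ell-R]$. The coefficient of $\sin(jkx)$ in $\chi$ is $(j/k)[1+O(j^2y^2/\ell^2)]$, and it is exactly $1/k$ for $j=1$. Hence, at time $t'$,
\begin{equation*}
\psi^0(\ell-z)=\bar J_0(t')\,S(z)+\tO(\beta z/y),\qquad0\le z\le2y,
\end{equation*}
with $\bar J_0$ as in (\ref{Xi}). (An injection more recent than $T_1$ contributes $O(e^{-cR})$ to both sides.) It follows that $\bar J\equiv\mu\int\psi(\ell-z)\chi(z)dz=\bar J_0+\tO(\beta/y)$.

In the variable $z=\ell-x$, (\ref{back}) is the noiseless equation (\ref{phi}) with $F=h^2$. The lemma with $J_0=0$ and $m=\tO(\beta)$ gives
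\begin{equation}
\psi(\ell-z)=\bar\phi_{\bar J}(z)+\tO(\beta/y),\qquad|z|\le R.
\label{tip}
\end{equation}
This also holds during the first time $T_1$ of the backward evolution, since $\psi=\psi_\alpha+O(e^{-cR})$ near the tip then. Taking $z=R$, we find that $\psi-\psi^0$ has the boundary value $-g(\bar J_0)+\tO(\beta/y)$ at $x=\ell-R$.

At time $t$, this difference equals $[-\alpha a\cos kx+\tO(\alpha/L)]\mathbf 1_{x>y}$, with $a=-\gamma^{-1}\log\alpha$. The cosine is orthogonal to the lowest mode, up to the missing interval $[0,y]$. So these data leave only $\tO(\alpha/y)$ after a time $T/8$.

Now let $\tilde\psi$ be the solution built in the same way from $\tilde\alpha=\beta-\epsilon\Xi$, without injections. Note that $\Xi=\tO(\beta)$. Consider times in $[T/2,3T/4]$. The linear parts of $\psi$ and $\tilde\psi$ differ by $(\beta-\tilde\alpha)S=\epsilon\Xi S$, up to $O(\beta e^{-cq^2})$. The boundary values differ, at all times, by
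\begin{equation*}
b(t')=-\big[g(\bar J_0(t'))-g(\beta)\big]+\tO(\beta/y).
\end{equation*}
The bracket decays exponentially, on the scale $k^{-2}$, before the earliest injection. Its effect is therefore carried by the lowest mode. A boundary value $b$ feeds the coefficient of $S$ at the rate $\mu b\,[1+\tO(1/L)]$, so this effect is $-\epsilon\Xi S+\tO(\beta/L)$. The two contributions cancel, and $\psi-\tilde\psi=\tO(\beta/y)$ on $[0,\ell-R]$. The two values of $\bar J$ then differ by $\tO(\beta/y)$ as well. By (\ref{tip}),
\begin{equation}
\sup_x|\psi-\tilde\psi|=\tO(\beta/y)\qquad\text{at time }T/2.
\label{match}
\end{equation}

\paragraph{The bulk.} We now bound (\ref{B}) with $a=0$. On $[0,\ell/2]$ the nonlinear term of (\ref{back}) is exponentially small in $\ell$, and $\psi$ can be replaced by the linear solution with the same data. These data differ from the stationary solution $\alpha S$ only for $x\ge y$. Include $t$ among the times $t_j$. The heat kernel with absorption at $0$ gives, on $[0,R]$,
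\begin{equation*}
|\psi'|\le\tO(\beta/\mu)\sum_{t_j\ge t'}(t_j-t'+y^2)^{-3/2},\qquad|\psi''|\le\tO(\beta/\mu)\sum_{t_j\ge t'}(t_j-t'+y^2)^{-5/2}.
\end{equation*}
By (\ref{wr}) with $a=0$ and $J=1$, $B$ is negligible when $\phi=\phi_1$ and $\psi\propto S$. On $[0,R]$ we have $\phi=\phi_1+\tO(m)$ by (\ref{P2}), and $\psi=\psi'(0)S+\tO(\sup|\psi''|+k^2|\psi'(0)|)$. Hence $|B|\le\mu\,\tO[(m+k^2)\sup|\psi'|+\sup|\psi''|]$, and
\begin{equation*}
\int_{T/2}^t\langle|B|\rangle'\,dt'=\tO(\beta)\Big[\frac{\rho}{Ly}+\frac{1}{y^3}\Big]=\tO(\beta\rho L^{-5/3}).
\end{equation*}

The process $\exp[-\mu\int\phi\psi-\sum_{t_j<t'}s_jJ_{t_j}]$ is continuous across the times $t_j$. The martingale property therefore shows that the left-hand side of (\ref{P4}) equals $\langle e^{-\mu\int\phi\psi}\rangle'$ at time $T/2$, up to $\tO(\beta\rho L^{-5/3})$. The same holds for $\langle e^{-Z_{\tilde\alpha}(t)}\rangle'$, with $\tilde\psi$. By (\ref{match}), these two averages differ by $\mu\ell^2\langle Y\rangle'\,\tO(\beta/y)=\tO(\beta\rho L^{-5/3})$.

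Finally, (\ref{Z}) gives $\partial_\alpha\langle e^{-Z_\alpha}\rangle'=-e^{-\alpha}+\tO(\rho/L)$. Integrating from $\beta$ to $\tilde\alpha=\beta-\epsilon\Xi$ yields (\ref{P4}).

\section{Measurable consequences}\label{sec:meas}

For $n=2$, the integral over $r$ in (\ref{main}) can be done. The first term is then the integral over $I_1\times I_2$ of a velocity autocorrelation function $(2\pi^4/\ell^5)\,\mathcal C(\pi^2|t_1-t_2|/\ell^2)$, where
\begin{equation}
\mathcal C(\tau)=\int_0^\infty du\;\theta'(u)\,\theta'(u+\tau)\,\frac{\log\theta(u+\tau)-\log\theta(u)}{\theta(u+\tau)-\theta(u)}.
\end{equation}
This function is positive and decays as $e^{-3\tau}$. Its integral over both signs of the time difference is $\pi^2/3$, as (\ref{BDMM}) requires. In particular, the displacements over two long adjacent intervals are not independent. Their covariance is $(2/\ell)\int_0^\infty\tau\,\mathcal C(\tau)d\tau+\tO(L^{-4/3})$.

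Over a single long interval, the $n$-th cumulant grows at the rate $\Lambda^{(n)}(0)$, up to an offset of order $1/L$. As in \cite{BDMM}, define an effective width by writing the velocity $\Lambda'(0)$ as $2-\pi^2/L_{\rm eff}^2$. Then $L_{\rm eff}=\ell+\gamma_E+O(1/L)$. From $\Psi(1-\lambda)=-\gamma_E-\sum_{j\ge2}\zeta(j)\lambda^{j-1}$ one gets, for $n\ge2$,
\begin{equation}
\Lambda^{(n)}(0)=\frac{2\pi^2n!\,\zeta(n)}{L_{\rm eff}^3}\Big[1+\frac{a_n}{L_{\rm eff}}+O(L^{-2})\Big],\qquad
a_n=3-\frac{1}{\zeta(n)}\Big[\frac32\sum_{j=2}^{n-1}\zeta(j)\zeta(n+1-j)+\frac{2K^{(n-1)}(0)}{(n-1)!}\Big].
\end{equation}
The $a_n$ are pure numbers, independent of $F$.

The integrand of $\cK$ is convex in $\theta$ and has a double zero at $\theta=1$. So $0<\cK(r)\le\frac34[r-\log(1+r)]$. It follows that all the derivatives of $K$ at $0$ are positive, and that $K'(0)\le\frac34[2\zeta(3)-\zeta(2)]$. As $\zeta(2)^2>2\zeta(3)$, we obtain
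\begin{equation}
2.3<a_2<3,\qquad a_n<0\quad\text{for all }n\ge3.
\end{equation}
The simulations of a lattice model in \cite{BDMM} suggested that the single length $L_{\rm eff}$ accounts for all the cumulants. For (\ref{noisy}), this holds only up to relative corrections of order $1/L$. The variance lies above that prediction, and every higher cumulant lies below it. No other choice of a single width can remove these corrections, since the $a_n$ are not all equal.

\section{Conclusion}

We have obtained the joint cumulants of the trajectory of a weakly noisy pulled front, with an error smaller than the first correction to its L\'evy limit. They are those of a sum of independent delayed jumps, plus a term proportional to the overlap of the time intervals. This term has two parts. The one involving $K$ is the loss of velocity caused by the lag of the bulk behind the tip, during the relaxation of a jump. The other involves only the digamma function.

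Some questions remain open. Theorem~1 is limited to times up to $L^3$. Theorem~2 concerns infinite times, but we have not shown that (\ref{long}) can be differentiated at $\lambda=0$. The exponents $4/3$ and $13/3$ are probably not optimal. We expect (\ref{results}) to extend to other models whose saturation acts in the bulk, after a rescaling and with their own length $\ell$ and velocity, but our proof covers only (\ref{noisy}).

\appendix

\section{The travelling waves}\label{waves}

For a velocity $2\gamma$ close to $2$, take the orbit of $U''+2\gamma U'+U-F(U)=0$ which leaves the saddle $U=1$, normalized by $U(0)=1/2$. It decreases until its first zero. On compact sets it is a Lipschitz function of $k^2$. For $k=0$ one has $e^xU=A_1x+A_2+o(1)$, with $A_1>0$ \cite{VS}.

The function $f=e^{\gamma x}U$ solves $f''+k^2f=e^{\gamma x}F(U)=O(e^{-\gamma x}f^2)$. Beyond a large fixed point, the variation of constants formula is a contraction among functions of at most linear growth. It depends on $k^2$ in a Lipschitz way, thanks to the factor $e^{-\gamma x}$. Hence
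\begin{equation*}
f=[A_1+O(k^2)]\,S(x)+[A_2+O(k^2)]\cos kx+O(e^{-x/2}),
\end{equation*}
and likewise for $f'$. A translation by $-A_2/A_1+O(k^2)$ puts the first zero of $U$ at $\ell$. For $k=0$, this is the translation which defines $A$. We obtain (\ref{Phi}), with an amplitude $A+O(k^2)$.

\section{Bounds on the noise}\label{noise}

Let $\varpi$ solve $\partial_t\varpi=\varpi''-\varpi+\text{noise}$, with the noise of (\ref{phi}) and $\varpi(\cdot,0)=0$. The event $\cA_t$ is that, at all times up to $t$ and for all $x$,
\begin{equation}
Y\le e^{q^5},\qquad|\varpi|\le e^{q^5}(1+x^2)\,e^{\gamma(x-\ell)/2}.
\label{A}
\end{equation}
By the supermartingale inequality, the first bound fails with probability at most $e^{C_0q^2+q^3-q^5}$. We stop the noise at that time.

The noise has a variance density at most $L^Ce^{\gamma(x-\ell)}\phi$. With $p_u$ the heat kernel, the quadratic variation of the stochastic integral $\varpi(x,t)$ is at most
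\begin{equation*}
L^Ce^{\gamma(x-\ell)}\int_0^te^{-2u}\,du\int p_u^2(x-x')\,e^{\gamma(x'-x)}\,\phi(x',t-u)\,dx'.
\end{equation*}
The inner integral is at most $Cu^{-1}e^{u/2}\ell^2e^{q^5}$, by the bound on $Y$. For $u\le1$ it is also at most $Cu^{-1/2}e^{|x|}$, because $h\le1$. Splitting at $u=e^{-2|x|}$, we bound the quadratic variation by $L^C(1+|x|)e^{q^5+\gamma(x-\ell)}$. So, at a given point, $|\varpi|$ exceeds half of its bound in (\ref{A}) with probability at most $2\exp[-e^{q^5/2}(1+|x|)^3]$.

We sum this over a space-time grid of local mesh $e^{-C(\ell+|x|)}$. Between grid points, $h\le1$ bounds the quadratic variation of an increment of $\varpi$ by $Ce^{2|x|}(|\delta x|+|\delta t|^{1/2})$, and the usual dyadic chaining applies. This shows that $\cA_{C_0T}$ has probability $1-O(e^{-cq^5})$.

The difference $\phi-\varpi$ solves a heat equation with the source $k^2\phi-\cN+\varpi$. This gives (i). Duhamel's formula over the last $\min(t,1)$ units of time, with $\cN\ge0$ and (\ref{A}), gives (ii).

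For (iii) we follow the method of \cite{Tribe}. For $0<u\le1$ let
\begin{equation*}
W(x,u)=\frac{C}{u\,(1+e^{-z})},\qquad z=\frac{x-\ell-R}{\sqrt u}.
\end{equation*}
One has $u\,\partial_uW/W=-1-z/[2(1+e^z)]$ and $u(W''-2\gamma W'+W)/W\le2$. For $C$ large it follows that $\partial_uW\ge W''-2\gamma W'+W-W^2/2$. Indeed, the term in $z$ suffices for $z\le-12$, and the quadratic term suffices for $z>-12$.

By It\^o's formula, the drift of $1-\exp[-2N\int h(\cdot,t')W(\cdot,t-t')]$ for $t-1\le t'<t$ is at most the positive part of $2N\int h(h-\frac12)W^2$. On $\cA_{t'}$, (ii) gives $h\le1/2$ for $x\ge R$. The region $x<R$ contributes $O(Ne^{-2\ell})$. As $t'\to t$, $W$ diverges for $x>\ell+R$. The probability in (iii) is therefore at most
\begin{equation*}
2N\Big\langle\mathbf 1_{\cA_{t-1}}\int h(\cdot,t-1)\,W(\cdot,1)\Big\rangle+O(Ne^{-2\ell})\le C\mu\ell^2e^{q^5-\gamma R}+O(Ne^{-2\ell})\le e^{2q^5-\gamma R}.
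\end{equation*}

\end{document}
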